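# Radiative transfer with polarization from Maxwell's equations in a random medium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the radiative transfer equation with polarization and varying refractive index from Maxwell's equations in a static, weakly random medium in $\mathbb R^3$. The same theorem covers acoustic waves and elastic waves with mode conversion. The fluctuations may be any bounded stationary field with finite range of dependence. The limit is deterministic and holds with overwhelming probability, uniformly in the initial data. It is valid for all macroscopic times if the background is analytic or has no conjugate points. For every smooth background it is valid until a set of rays of positive measure from some point returns to that point.

## 1. Introduction

Chandrasekhar [Ch] introduced the transfer equation for polarized light on phenomenological grounds. Ryzhik, Papanicolaou and Keller [RPK] obtained it by a formal expansion from Maxwell's equations with a slowly varying background, together with its acoustic and elastic analogues. Bosboom, Schlottbom and Schwenninger [BSS] proved that it is well posed. We prove that it describes the waves.

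**Previous results.** Without randomness, the transport of polarization was justified in [GMMP]. For a static random medium with correlation length comparable to the wavelength, the kinetic limit is known in the following cases.

- The Schrödinger equation: Spohn [Sp] for short times and Erdős and Yau [EY] for all times. Chen [C] proved self-averaging on the lattice.
- A harmonic lattice with random masses: Lukkarinen and Spohn [LS].
- The scalar wave equation: Butz [Bu].

These proofs use graph expansions. Their backgrounds are homogeneous and their limit equations are scalar. Black, Drogin and Hernández [BDH] proved time-averaged diffusion beyond the kinetic time, without graphs, for the Gaussian Anderson model. To my knowledge, the polarized equation had not been derived in this regime even for a homogeneous background.

**What is new.** Theorem 1 establishes the matrix-valued equations of [RPK] for electromagnetic, acoustic and elastic waves. It allows a variable background with caustics and trapped rays. It also allows non-Gaussian, discontinuous fluctuations with no product structure.

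The proof shows that the evolution of the Wigner function closes once the random Green function is known at distances of order one wavelength. It then identifies that local Green function.

**Ideas used from elsewhere.** The combination of square-root cancellation, $\ell^4$ resolvent bounds and a self-consistent equation comes from [BDH]. The moment argument in Section 5 is a version of Stein's method as used in random matrix theory [HKR]. Conditions on returning rays appear in the deterministic works [SZ, Ca].

## 2. Results

### The model

Let $Q_1,Q_2,Q_3$ be real symmetric matrices and $Q(\xi)=\sum Q_l\xi_l$. Let $A\in C_b^\infty(\mathbb R^3)$ be real symmetric and uniformly positive. Put $p(x,\xi)=A^{-1/2}Q(\xi)A^{-1/2}$.

**(A1)** For $\xi\neq0$, the positive eigenvalues of $p$ are $\Omega_\tau=c_\tau(x)|\xi|$, with constant multiplicities. The speeds $c_\tau$ and their mutual differences are bounded away from zero. We write $\Pi_\tau$ for the spectral projections.

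**(A2)** The fluctuation is a finite sum $V(x)=\sum_m\nu_m(x/h)V_m(x)$ with real symmetric $V_m\in C_b^\infty$. The real random field $\nu=(\nu_m)$ is measurable, stationary, bounded and centred. Its covariance $\Gamma_{mn}(y)=\mathbb E\,\nu_m(y)\nu_n(0)$ is continuous. Its restrictions to any two sets at distance at least $\ell$ are independent.

We study, as $h\to0$,
$$A^{1/2}(1+\sqrt h\,V)A^{1/2}\,\partial_tU+\sum_lQ_l\partial_lU=0 .$$
This includes Maxwell's equations, with $U=(\mathbf E,\mathbf H)$ and $A=\operatorname{diag}(\epsilon I,\mu I)$. It also includes acoustics and isotropic elasticity in velocity–stress form.

Set $\lambda=\sqrt h$, $M=1+\lambda V$, $D=-i\nabla$ and $u=A^{1/2}U$. The equation becomes
$$ihM\partial_tu=Pu,\qquad P=A^{-1/2}Q(hD)A^{-1/2}=\operatorname{Op}(p+hp_1).\tag{1}$$
Here $\operatorname{Op}$ is the semiclassical Weyl quantization, and
$$p_1=\tfrac1{2i}\sum_l\big(A^{-1/2}Q_l\,\partial_lA^{-1/2}-\partial_lA^{-1/2}\,Q_lA^{-1/2}\big).$$

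### The transport equation

Write $\{a,b\}=\partial_\xi a\cdot\partial_xb-\partial_xa\cdot\partial_\xi b$ and $\hat\Gamma(\xi)=\int e^{-i\xi y}\Gamma(y)\,dy$. Define
$$\Theta[g](x,\xi)=\sum_{m,n}\int\hat\Gamma_{mn}(\xi-\xi')\,V_m(x)g(x,\xi')V_n(x)\,\frac{d\xi'}{(2\pi)^3},\qquad g_\omega=(p-\omega-i0)^{-1}.$$
In the next formulas, $\omega$ is set equal to $\Omega_\tau(x,\xi)$ after $\Theta$ is applied:
$$\Sigma_\tau=\omega^2\,\Pi_\tau\Theta[g_\omega]\Pi_\tau,\qquad(\mathcal KW)_\tau=2\pi\omega^2\sum_\sigma\Pi_\tau\Theta\big[W_\sigma\,\delta(\Omega_\sigma-\omega)\big]\Pi_\tau .$$
Let $N_\tau=\Pi_\tau(\tfrac12\{p,\Pi_\tau\}+ip_1)\Pi_\tau$. The radiative transfer system for the coherence matrices $W_\tau=\Pi_\tau W_\tau\Pi_\tau$ is
$$\partial_tW_\tau+\Pi_\tau\{\Omega_\tau,W_\tau\}\Pi_\tau+[N_\tau,W_\tau]=i(\Sigma_\tau W_\tau-W_\tau\Sigma_\tau^*)+(\mathcal KW)_\tau.\tag{2}$$

Let $\mathcal A$ be the space of Hermitian symbols $a=\sum a_\tau$ with $a_\tau=\Pi_\tau a_\tau\Pi_\tau\in C_c^\infty(\mathbb R^3\times(\mathbb R^3\setminus0))$. The generator dual to (2) is
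$$(\mathcal La)_\tau=(\mathcal Ta)_\tau+i(a_\tau\Sigma_\tau-\Sigma_\tau^*a_\tau)+(\mathcal Ka)_\tau,\qquad(\mathcal Ta)_\tau=\Pi_\tau\{\Omega_\tau,a_\tau\}\Pi_\tau+[N_\tau,a_\tau].$$
The negative frequency branches follow by complex conjugation.

The rays of $\Omega_\tau$ are the unit speed geodesics of the metric $c_\tau^{-2}dx^2$. Let $T_*$ be the supremum of all $T$ with this property: for every $x$ and $\tau$, almost no direction at $x$ launches a ray that returns to $x$ at a time in $(0,T]$.

**Theorem 1.** *Assume (A1) and (A2). Let $T<T_*$, $a\in\mathcal A$, $\varepsilon>0$ and $N<\infty$. There is $C$ such that, for all small $h$ and all deterministic $f$ with $\|f\|_{L^2}\le1$, the solution of (1) with $u(0)=f$ satisfies*
$$\mathbb P\Big(\sup_{0\le t\le T}\big|\langle\operatorname{Op}(a)u(t),u(t)\rangle-\langle\operatorname{Op}(e^{t\mathcal L}a)f,f\rangle\big|>\varepsilon\Big)\le Ch^N .$$

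In particular, suppose the data have Wigner measure $W^0$. Then $\langle\operatorname{Op}(a)u(t),u(t)\rangle$ converges to $\sum_\tau\int\operatorname{tr}(a_\tau\,dW_\tau(t))$, where $W$ solves (2) with data $\Pi_\tau W^0\Pi_\tau$. The convergence is in probability, and almost sure along any sequence with $\sum h_n^N<\infty$ for some $N$.

**Proposition 2.** *Always $T_*\ge\pi/\max_\tau\|\nabla c_\tau\|_\infty$. If each metric $c_\tau^{-2}dx^2$ is real-analytic or has no conjugate points, then $T_*=\infty$.*

Refocusing can change the local Green function at leading order [CK]. We therefore expect that the restriction $T<T_*$ cannot be removed in general, but we do not prove this.

**Corollary 3.** *Consider Maxwell's equations with permeability $\mu(x)$ and permittivity $\epsilon(x)(1+\sqrt h\,\nu(x/h))$, where $\Gamma$ is radial. Put $c=(\epsilon\mu)^{-1/2}$ and $\Omega=c|\xi|$. In a local orthonormal frame $z_1(\xi),z_2(\xi)$ of $\xi^\perp$, the limiting $2\times2$ coherence matrix solves, for $t<T_*$,*
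$$\partial_t\mathcal W+\{\Omega,\mathcal W\}+\Sigma\mathcal W=n(J\mathcal W-\mathcal WJ)+\int_{|\xi'|=|\xi|}\sigma\,\mathsf T\,\mathcal W(\xi')\,\mathsf T^*\,dS(\xi').$$
*Here $J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}$, $\mathsf T_{\alpha\gamma}=z_\alpha(\xi)\cdot z_\gamma(\xi')$, and*
$$\sigma=\frac{c|\xi|^2}{16\pi^2}\hat\Gamma(\xi-\xi'),\qquad\Sigma I_2=\int\sigma\,\mathsf T\mathsf T^*\,dS,\qquad n=|\xi|\,z_1\cdot(\nabla c\cdot\nabla_\xi)z_2 .$$

This is the equation studied in [BSS].

## 3. Preliminaries

Norms are $L^2$ norms or operator norms, and inner products are linear in the first slot. Let $S=C_b^\infty(\mathbb R^6)$, matrix-valued, and let $S^0\subset S$ be the classical symbols of order zero. Symbols may depend boundedly on parameters. We use the standard calculus and Wigner measures [Zw, GMMP], including $\|\operatorname{Op}(b)\|\le\sup|b|+o(1)$.

**Elliptic parametrices.** Fix compact intervals $I\Subset I'\subset(0,\infty)$. Choose a real $\beta\in C_c^\infty(\mathbb R^3\setminus0)$ equal to $1$ at every $\xi$ for which some $\Omega_\tau(x,\xi)$ lies in $[\frac12\min I',2\max I']$. We also write $\beta$ for $\beta(hD)$. For $\operatorname{Re}z\in I'$ and $|\operatorname{Im}z|\le1$, the symbols
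$$e=(1-\beta)(p-z)^{-1},\qquad e_0=\Big(1-\beta\sum_\tau\Pi_\tau\Big)(p-z)^{-1},\qquad e_\tau=(\Omega_\tau+z)\beta\Pi_\tau$$
are bounded in $S^0$. They satisfy
$$(p-z)^{-1}=e_0+\sum_\tau\frac{e_\tau}{\Omega_\tau^2-z^2},\tag{3}$$
$$(P-z)\operatorname{Op}(e)=1-\beta+O(h),\qquad(P-z)\operatorname{Op}(e_0)=1-\sum_\tau\operatorname{Op}(\beta\Pi_\tau)+O(h).\tag{4}$$
Formula (4) also holds with the factors reversed.

The covariance is continuous, positive definite and compactly supported, so $\hat\Gamma\in L^1\cap C_b^\infty$. By (3) and polar coordinates, $\Theta[bg_\omega]\in S$ for $b\in S$, smoothly in $\omega>0$. Also $\Theta[g]^*=\Theta[g^*]$.

**Lemma 4.** *The flow $e^{t\mathcal L}$ is well defined on $\mathcal A$ and smooth in $t$. For $a\in\mathcal A$, let*
$$t_a=\tfrac12(\{p,a\}-\{a,p\})+i[p_1,a],$$
*the principal symbol of $\frac ih[P,\operatorname{Op}(a)]$. Then $\Pi_\tau t_a\Pi_\tau=(\mathcal Ta)_\tau$.*

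*Proof.* The flow $e^{t\mathcal T}$ solves linear ODEs along rays, so it preserves $\mathcal A$ and the frequency set $\bigcup_\tau\Omega_\tau(\operatorname{supp}a_\tau)$. The operator $\mathcal L-\mathcal T$ enlarges neither this set nor the support in $x$. For a fixed frequency set it is bounded in each $C^k$. The Dyson series therefore converges in each $C^k$.

Let $a=a_\tau$, $\Pi=\Pi_\tau$ and $q=p-\Omega_\tau$, and let $\partial,\partial'$ be coordinate derivatives. Differentiating $\Pi q=0$ and $a=\Pi a\Pi$ gives
$$\Pi\,\partial q\,\partial'a\,\Pi=-\Pi\,\partial\Pi\,q\,\partial'\Pi\,a,\qquad\Pi\,\partial a\,\partial'q\,\Pi=-a\,\partial\Pi\,q\,\partial'\Pi\,\Pi .$$
Hence $\Pi(\{q,a\}-\{a,q\})\Pi=[\Pi\{p,\Pi\}\Pi,a]$, which gives the $\tau$ block. For $\sigma\ne\tau$, both $\Pi_\sigma\partial p\,\partial'a\,\Pi_\sigma$ and $\Pi_\sigma\partial a\,\partial'p\,\Pi_\sigma$ equal $(\Omega_\tau-\Omega_\sigma)\,\partial\Pi_\sigma\,a\,\partial'\Pi_\sigma$. So the $\sigma$ block vanishes. ∎

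By duality, measure solutions of (2) are unique. Both (1) and (2) have finite speed of propagation. We therefore assume from now on that the $V_m$ have compact support.

**Cells.** Let $\chi_j$ be the indicator of the cell $\ell h(j+[0,1)^3)$, with corner $x_j=\ell hj$. Let $\chi_j'$ and $\chi_j''$ be the indicators of the concentric blocks of $3^3$ and $5^3$ cells. Then $V\chi_j$ is independent of $V(1-\chi_j')$, and $V\chi_j'$ is independent of $V(1-\chi_j'')$.

Call an operator $L$ *local* if $\|\chi_jL\chi_k\|\le C_N(1+|j-k|)^{-N}$ for all $N$ and all $j,k\in\mathbb Z^3$, with deterministic constants independent of $h$. Local operators form a $*$-algebra containing $V$ and $\operatorname{Op}S$. Taylor's formula gives
$$\chi_j''\operatorname{Op}(b)=\chi_j''\,b(x_j,hD)+O(h).\tag{5}$$

From now on $j,k$ range over the $O(h^{-3})$ cells meeting a fixed ball that contains a neighbourhood of the supports of the $V_m$. Put
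$$|u|_4=\Big(\sum_j\|\chi_j''u\|^4\Big)^{1/4}.$$

Let $\tilde V$ be an independent copy of $V$, with expectation $\tilde{\mathbb E}$. Define
$$\mathcal S[X]=\tilde{\mathbb E}\,\tilde VX\tilde V=\sum_j\tilde{\mathbb E}\,\chi_j\tilde VX\tilde V\chi_j',\qquad\text{so that}\quad\|\mathcal S[X]\|\le C\max_j\|\chi_j'X\chi_j'\|.\tag{6}$$

**Probabilistic notation.** We write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\le\zeta Y$ with $\mathbb E\zeta^q\le C_{q,\varepsilon}h^{-\varepsilon}$ for all $q<\infty$ and $\varepsilon>0$, uniformly in all parameters. This relation is stable under products and under maxima over $h^{-C}$ indices. An event is *overwhelming* if its complement has probability $O(h^N)$ for every $N$.

**Resolvents.** Call $z=\omega+ihs$ *admissible* if $\omega\in I$ and $1\le s\le h^{-1/10}$. Set
$$R_0=(P-z)^{-1},\qquad R=(P-zM)^{-1},\qquad K_{\omega,\eta}=|P-\omega-i\eta|^{-1/2},\qquad K=K_{\omega,h}.$$
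For small $h$ we have $M\ge\frac12$. Taking imaginary parts gives
$$\|R\psi\|^2\le\frac2{sh}|\langle R\psi,\psi\rangle|,\qquad\|R\|\le\frac2{sh}.\tag{7}$$

## 4. A priori bounds

**Lemma 5.** *For local $L$ and admissible $z$,*
$$|LKu|_4\le C|\log h|^{1/2}\|u\|,\qquad|LR_0u|_4\le C(sh)^{-1/2}\|u\|.$$

*Proof.* Sogge's theorem [So] states that $\|1_{[k,k+1]}(\sqrt{-\Delta})\|_{L^2\to L^4}\le C(1+k)^{1/4}$ on a closed Riemannian 3-manifold. Summing over $k$ by Cauchy–Schwarz gives, for $E\in I'$,
$$\|v\|_{L^4}\le Ch^{-1/4}\big(\|v\|+h^{-1}\|(h^2\Delta+E^2)v\|\big).$$

Let $u$ be a unit vector in the range of $1_{[E,E+h]}(P)$, and put $u_\tau=\operatorname{Op}(\beta\Pi_\tau)u$. By (4), $u=\sum u_\tau+O_{L^2}(h)$. Let $\Delta_\tau$ be the Laplacian of $c_\tau^{-2}dx^2$. Since
$$(\Omega_\tau^2-E^2)\beta\Pi_\tau=(\Omega_\tau+E)\beta\Pi_\tau(p-E),$$
we have $(h^2\Delta_\tau+E^2)u_\tau=O_{L^2}(h)$.

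Multiply by a spatial cutoff, which adds another $O(h)$, and transplant to a large torus. The $L^4$ norm of $u_\tau$ on any fixed ball is then $O(h^{-1/4})$. Hölder's inequality on each cell gives $|u|_4\le Ch^{3/4}h^{-1/4}=Ch^{1/2}$.

Cover $I'$ by consecutive intervals $J_n$ of length $h$. For bounded $F$ and any $u$, Cauchy–Schwarz gives
$$|F(P)u|_4\le C\Big[\Big(\sum_nh\sup_{J_n}|F|^2\Big)^{1/2}+\sup_{\mathbb R\setminus I'}|F|\Big]\|u\|.$$
This proves both bounds for $L=1$. For general $L$, use this result on a larger ball together with Young's inequality. The cells outside that ball contribute $O(h^\infty)$. ∎

The next three lemmas also hold, uniformly and with the same proofs, when $V$ is restricted to any deterministic union of cells.

**Lemma 6.** *For $B\in\operatorname{Op}S$, $\omega_1,\omega_2\in I$ and $h\le\eta\le1$,*
$$\|K_{\omega_1,\eta}VBK_{\omega_2,\eta}\|\prec\eta^{-1/2}.$$

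*Proof.* Write $K_i=K_{\omega_i,\eta}$. We have $\|(1-\beta)K_i\|\le C$: use (4) on the spectral subspace $|P-\omega_i|\le1$, and $K_i\le1$ on its complement. So, up to $O(\eta^{-1/2})$, the operator is $\sum_jX_j$ with $X_j=K_1\beta V\chi_jB\beta K_2$.

Put $\theta=\sum_j\chi_j$. Lemma 5 gives the deterministic inequalities
$$\sum X_jX_j^*\le C|\log h|\,|\theta\beta K_1|^2,\qquad\sum X_j^*X_j\le C|\log h|\,|\theta B\beta K_2|^2 .$$
The operators $\theta\beta$ and $\theta B\beta$ are bounded and have Hilbert–Schmidt norm $O(h^{-3/2})$. Their Schatten $q$-norms are therefore $O(h^{-3/q})$ for $q\ge2$.

Split the indices into eight parity classes. Within a class the $X_j$ are independent and centred. The noncommutative Khintchine inequality [LP] states that, for independent random signs and $q\ge2$,
$$\Big(\mathbb E\big\|\textstyle\sum\pm X_j\big\|_q^q\Big)^{1/q}\le C_q\max\Big(\big\|(\textstyle\sum X_jX_j^*)^{1/2}\big\|_q,\ \big\|(\textstyle\sum X_j^*X_j)^{1/2}\big\|_q\Big).$$
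After symmetrization it gives
$$\Big(\mathbb E\big\|\textstyle\sum X_j\big\|^q\Big)^{1/q}\le C_q|\log h|^{1/2}h^{-3/q}\eta^{-1/2}.$$
Since $q$ is arbitrary, the lemma follows. ∎

**Lemma 7.** *For admissible $z$, $R=KXK$ with $\|X\|\prec1$.*

*Proof.* Fix a small $\varepsilon>0$. Let $\eta=\max(h^{1-\varepsilon},sh)$, $z'=\omega+i\eta$ and $K'=K_{\omega,\eta}$. Then $(P-z')^{-1}=K'UK'$ with $U$ unitary. By Lemma 6, $\|\lambda z'K'VK'\|\le\frac12$ on an overwhelming event. On this event the Neumann series gives $R(z')=K'X'K'$ with $\|X'\|\le2$.

Now use
$$R(z)=R(z')+R(z')\big[(z-z')M+(z-z')^2MR(z)M\big]R(z').$$
If $z\ne z'$, the bracket has norm at most $C\eta^2/h$ by (7). Since $\|K'\|^2\le\eta^{-1}$ and $K'\le K$, we get $\|X\|\le Ch^{-\varepsilon}$. Off the event, the identity $R=R_0+R_0(\lambda zV+hz^2VRV)R_0$ gives $\|X\|\le C/h$. ∎

The resolvent is not locally compact, because $P$ may have an infinite-dimensional kernel. The next lemma separates its noncompact part.

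Let $k_y=h^{-3/2}\check\beta((\cdot-y)/h)$ times a standard basis vector. Write $\operatorname{av}_y$ for the average over $y\in\operatorname{supp}\chi_j''$ and over basis vectors. Bounding by the Hilbert–Schmidt norm gives, for any operator $Y$,
$$\|Y\beta\chi_j''\|^2\le C\operatorname{av}_y\|Yk_y\|^2,\qquad\|\chi_j''\beta Y\beta\chi_j''\|^2\le C\operatorname{av}_{x,y}|\langle Yk_y,k_x\rangle|^2.\tag{8}$$
The function $k_y$ decays rapidly away from cell $j$. Lemma 5 therefore gives $\|KLk_y\|\le C|\log h|^{1/2}$ for local $L$.

**Lemma 8.** *Let $\mathcal R$ be $R$ or $R^*$, and let $B\in\operatorname{Op}S$. Then*
$$\mathcal RB\chi_j''=\mathcal RB\beta\chi_j''+L\chi_j''+KX_j,\qquad L\text{ local},\quad\|X_j\|\prec\lambda.\tag{9}$$
*Moreover,*
$$\|\chi_k''B\mathcal R\chi_j''\|\le\gamma_{kj}+O_\prec(\lambda),\qquad\text{where}\quad\sum_k\gamma_{kj}^4\prec1.\tag{10}$$

*Proof.* By (4),
$$R(1-\beta)=\operatorname{Op}(e)+R\big(\lambda zV\operatorname{Op}(e)+O(h)\big),$$
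and similarly for $R^*$. Also $[B,\beta]=O(h)$ and $h\|K\|\le\lambda$. Lemmas 5 and 7 now give (9).

For (10), apply (9) with $B=1$ and multiply on the left by $\chi_k''B$. The local term is summable in $k$. By (8) and Jensen's inequality,
$$\sum_k\|\chi_k''B\mathcal R\beta\chi_j''\|^4\le C\operatorname{av}_y|B\mathcal Rk_y|_4^4\prec1.\qquad∎$$

## 5. The fluctuation estimate

**Proposition 9.** *Let $z_1,z_2$ be admissible, with associated operators $R_i,K_i$. Let $B\in\operatorname{Op}S$ and $\psi_1,\psi_2,\phi\in L^2$ be deterministic. Put $u=R_1\psi_1$ and $w=R_2\psi_2$. Then*
$$F:=\lambda\langle Vu,Bw\rangle-hz_1\langle\mathcal S[R_1]u,Bw\rangle-h\bar z_2\langle u,\mathcal S[BR_2]w\rangle\prec h^{1/4}\|K_1\psi_1\|\|K_2\psi_2\|,\tag{11}$$
$$\big\langle(\lambda V-hz_1\mathcal S[R_1])u,K_1\phi\big\rangle\prec h^{1/4}\|K_1\psi_1\|\|\phi\|.\tag{12}$$

*Proof.* Normalize $\|K_i\psi_i\|=1$. Write $\|u\|_*=\|K_1^{-1}u\|$ and $\|w\|_*=\|K_2^{-1}w\|$. Both are $\prec1$ by Lemma 7. Put
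$$m_j=\|\chi_j''u\|+\|\chi_j''w\|+\|\chi_j''Bw\|.$$
Lemma 5, the bound $\|K_i\|^2\le1/h$ and Cauchy–Schwarz give
$$\sum m_j^4\prec1,\qquad\sum m_j^2\prec h^{-1},\qquad\sum m_j^3\prec h^{-1/2}.\tag{13}$$

Fix $j$. A prime denotes an object computed in the medium $V'=V(1-\chi_j')$, and a double prime one computed in $V''=V(1-\chi_j'')$. The map $\mathcal S$ is left unchanged. For $\circ\in\{\prime,\prime\prime\}$,
$$R_i-R_i^\circ=\lambda z_iR_i^\circ V\chi_j^\circ R_i.\tag{14}$$
By Lemmas 5 and 7, for local $L$,
$$\|u-u^\circ\|_*+\|w-w^\circ\|_*\prec\lambda m_j,\qquad\|\chi_j''L(R_i-R_i^\circ)\chi_j''\|\prec\lambda.\tag{15}$$

*Step 1: decomposition into conditionally centred terms.* For a matrix field $Z$, set
$$\Psi_j(Z)=hz_1\langle Z\chi_jR_1Z\chi_j'u,Bw\rangle+h\bar z_2\langle Z\chi_ju,BR_2Z\chi_j'w\rangle .$$
By (6),
$$F=\sum_j\big[\lambda\langle V\chi_ju,Bw\rangle-\tilde{\mathbb E}\Psi_j(\tilde V)\big].$$
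Identity (14) gives exactly
$$\lambda\langle V\chi_ju,Bw\rangle=\lambda\langle V\chi_ju',Bw'\rangle+hz_1\langle V\chi_jR_1'V\chi_j'u,Bw\rangle+h\bar z_2\langle V\chi_ju',BR_2'V\chi_j'w\rangle .$$
By (15), the last two terms sum to $\Psi_j''(V)+O_\prec(h\lambda m_j^2)$. Likewise $\Psi_j(\tilde V)=\Psi_j''(\tilde V)+O_\prec(h\lambda m_j^2)$. Hence
$$F=\sum_jY_j+O_\prec(\lambda),\qquad Y_j=\lambda\langle V\chi_ju',Bw'\rangle+\Psi_j''(V)-\tilde{\mathbb E}\Psi_j''(\tilde V).$$

We have $Y_j\prec\lambda m_j^2$. We also have $\mathbb E[Y_j\mid V'']=0$. Indeed, $V\chi_j$ is centred and independent of $V'$, while $V\chi_j'$ is independent of $V''$.

*Step 2: removing the medium near one cell.* Let $F_j=F''$, which is a function of $V''$. We claim that
$$F-F_j\prec\lambda(m_j+h).\tag{16}$$

In the first term of $F$, replacing $V$ by $V''$ costs $C\lambda m_j^2$. Replacing $u,w$ by $u'',w''$ costs $O_\prec(\lambda m_j)$, by (15) and the bound $\lambda\|K_1V''BK_2\|\prec1$ of Lemma 6.

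In the other two terms, replacing $u,w$ also costs $O_\prec(\lambda m_j)$. This is because $\|\mathcal S[LR_i]\|\prec1$ for $L\in\{1,B\}$ and $h\|K_1\|\|K_2\|\le1$.

By (14), replacing $R_i$ inside $\mathcal S$ costs at most
$$Ch\lambda\sum_k\|\chi_k'LR_i''\chi_j''\|\,\|\chi_k'R_i^*\chi_j''\|\,m_k^2 .$$
By (10) and (13), the sum is $\prec(\sum m_k^4)^{1/2}+h\sum m_k^2\prec1$. This proves (16). Together with (13) it gives
$$\max_j|F-F_j|\prec\lambda,\qquad\sum_j|Y_j||F-F_j|\prec h\sum m_j^3+h^2\sum m_j^2\prec\lambda .$$

*Step 3: moments.* Let $\Phi(F)=\bar F|F|^{2q-2}$ for an integer $q\ge1$. Then $\mathbb E\,Y_j\Phi(F_j)=0$, and
$$|\Phi(F)-\Phi(F_j)|\le C_q|F-F_j|\big(|F|+|F-F_j|\big)^{2q-2}.$$
Therefore, for some $\zeta\prec1$,
$$\mathbb E|F|^{2q}=\mathbb E\,F\Phi(F)\le\mathbb E\,\zeta\big(\lambda|F|^{2q-2}+\lambda^{2q-1}+\lambda|F|^{2q-1}\big).$$
Young's inequality gives $\mathbb E|F|^{2q}\le C_{q,\varepsilon}h^{-\varepsilon}\lambda^q$, which is (11).

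For (12), repeat the argument with $B=1$, $K_2=K_1$ and the deterministic vector $w=K_1\phi$. Then $w'=w''=w$, and the terms containing $R_2$ are absent. ∎

## 6. The effective Green function

Let $\Xi=\omega^2\operatorname{Op}\Theta[g_\omega]$. Let $C_0$ bound both its norm and its symbol for $\omega\in I$. For admissible $z$ with $s\ge2C_0$, define
$$G=(P-z-h\Xi)^{-1}=R_0(1-h\Xi R_0)^{-1}=R_0+R_0(h\Xi+h^2\Xi G\Xi)R_0 .$$
These formulas and Lemma 5 give, for local $L$,
$$\|\chi_j''LG\|\le C(sh)^{-1/2},\qquad G=KXK\ \text{ with }\ \|X\|\le C.\tag{17}$$
The proof of (9) applies to $G$ and $G^*$ as well.

**Lemma 10.** *Let $0<T_1<T_*$ and $B=\operatorname{Op}(b)$ with $b\in S$. Then*
$$\big\|\chi_j'\big(BG-(bg_\omega)(x_j,hD)\big)\chi_j'\big\|\le Ce^{-sT_1}+o(1),\tag{18}$$
*where $C$ and $o(1)$ are uniform in $j$, $\omega$ and $s$.*

*Proof.* *Step 1: a parametrix.* Choose $\rho>0$ below the relevant injectivity radii, with $T_1+\rho<T_*$. Let $\theta\in C_c^\infty([0,\rho))$ equal $1$ near $0$. Let $d=d_\tau(x,y)$ be the distance in the metric $c_\tau^{-2}dx^2$. Define the operator $\mathcal E_\tau$ by the kernel
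$$\mathcal E_\tau(x,y)=\frac{\theta(d)\,e^{izd/h}}{4\pi h^2c_\tau(y)^3\,d}.$$
On radial functions, $\Delta_\tau=\partial_d^2+(2/d+\kappa)\partial_d$ with $\kappa=O(d)$. Hence $(-h^2\Delta_\tau-z^2)\mathcal E_\tau=1+\mathcal F_\tau$, where
$$\mathcal F_\tau(x,y)=-\frac{e^{izd/h}}{4\pi h\,c_\tau(y)^3\,d}\Big(2iz\theta'+h\theta''+h\kappa\theta'+\kappa\theta\,(iz-h/d)\Big).$$
Both $h\mathcal E_\tau$ and $\mathcal F_\tau$ thus have kernels $h^{-1}r_y(x)$, with
$$r_y=\alpha\,e^{i\omega d/h},\qquad|\alpha|\le Cd^{-1}1_{d<\rho}.$$
In particular $\|r_y\|\le C$.

Put $\mathcal G=\operatorname{Op}(e_0)+\sum_\tau\operatorname{Op}(e_\tau)\mathcal E_\tau$. We have $(p-z)e_\tau=\beta\Pi_\tau(\Omega_\tau^2-z^2)$. Together with (4), this gives
$$(P-z-h\Xi)\,\mathcal G=1+O(h)+\sum_\tau\big(B_\tau\,h\mathcal E_\tau+B_\tau'\mathcal F_\tau\big),\qquad B_\tau,B_\tau'\in\operatorname{Op}S.\tag{19}$$

*Step 2: the local limit of the parametrix.* A unit vector $\psi=\chi_j'\psi$ has $\|\psi\|_{L^1}\le Ch^{3/2}$, so $\|\mathcal E_\tau\chi_j'\|\le Ch^{-1/2}$. By (5), we may freeze $be_0$ and $be_\tau$ at $x_j$ in $\chi_j'B\mathcal G\chi_j'$, at a cost $O(h^{1/2})$.

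In the variables $x=x_j+hX$ and $y=x_j+hY$, the kernel of $\mathcal E_\tau$ is bounded by $C/|X-Y|$. It is asymptotic to
$$\frac{e^{i\omega|X-Y|/c}}{4\pi c^2|X-Y|},\qquad c=c_\tau(x_j),$$
which is the kernel of $(c^2|D|^2-(\omega+i0)^2)^{-1}$. The frozen operator $(be_\tau)(x_j,D)$ is convolution with a Schwartz function. Dominated convergence in Hilbert–Schmidt norm and (3) show that (18) holds for $\mathcal G$, with right side $o(1)$.

*Step 3: reduction of the remainder.* By (17), (19) and the $L^1$ bound on $\psi$, it remains to prove
$$|\langle B'r_y,w\rangle|\le Ce^{-sT_1}+o(1),\qquad w=h^{1/2}G^*B^*\phi.\tag{20}$$
Here $B'$ is $B_\tau$ or $B_\tau'$, $\phi=\chi_j'\phi$ is a unit vector, $y\in\operatorname{supp}\chi_j'$, and $r_y$ is multiplied by a constant unit vector.

It suffices to prove (20) along sequences $h\to0$, with a constant independent of the sequence. By (17), $\|w\|\le Cs^{-1/2}$, so the case $s\to\infty$ is immediate. Otherwise, pass to a subsequence along which $s$ and $\omega$ converge, $y\to x_0$, and $w$ has a Wigner measure $\mu$. We keep the letters $s,\omega$ for the limits.

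*Step 4: propagation.* We have
$$(P-\bar z-h\Xi^*)w=h^{1/2}B^*\phi.$$
So $(p-\omega)\mu=0$. Thus $\mu$ is carried by the disjoint shells $\{\Omega_\sigma=\omega\}$, and $\mu=\Pi_\sigma\mu\Pi_\sigma$ on each of them.

Let $q\ge0$ be a scalar symbol in $C_c^\infty$, supported near the shell of $\tau$ and away from $x=x_0$. Then $\operatorname{Op}(q)B^*\phi=O(h^\infty)$. Pair the equation with $\operatorname{Op}(q)w$ and take $2/h$ times the imaginary part. Since $\Pi_\tau\{p,q\}\Pi_\tau=\{\Omega_\tau,q\}\Pi_\tau$, the limit gives
$$\int\{\Omega_\tau,q\}\,d\operatorname{tr}\mu\le-2(s-C_0)\int q\,d\operatorname{tr}\mu .$$

Let $O$ be the open set of points in a thin neighbourhood $\{|\Omega_\tau-\omega|<\varepsilon_0\}$ of this shell whose forward rays avoid $x_0$ during $[0,T_1]$. Apply the inequality to the forward transports of $q\in C_c^\infty(O)$. Gronwall's lemma gives
$$\operatorname{tr}\mu(O)\le Ce^{-2sT_1}.\tag{21}$$

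The amplitudes $\alpha$ converge in $L^2$ to some $\alpha_0$. So $r_y$ loses no mass at infinity in phase space, and its Wigner measure has trace
$$|\alpha_0(x)|^2dx\;\delta\big(\xi-\omega\nabla_xd_\tau(x,x_0)\big).$$
The point $(x,\omega\nabla_xd_\tau)$ lies on a ray that left $x_0$ less than time $\rho$ earlier. Since $T_1+\rho<T_*$, geodesic polar coordinates show that this point belongs to $O$ for almost every $x$.

We can therefore choose $q\in C_c^\infty(O)$ with $0\le q\le1$ so that $\limsup\|r_y-\operatorname{Op}(q)r_y\|$ is arbitrarily small. Finally,
$$|\langle B'\operatorname{Op}(q)r_y,w\rangle|\le C\|\operatorname{Op}(q)w\|+O(h),$$
and (21) gives (20). ∎

Two consequences of Lemma 10 are
$$\|\chi_j'G\chi_j'\|\le C,\qquad\big\|\mathcal S[BG]-\operatorname{Op}\Theta[bg_\omega]\big\|\le Ce^{-sT_1}+o(1).\tag{22}$$
For the second, note that both operators have kernels supported in $|x-y|\le\ell h$. It is therefore enough to compare the blocks $\chi_j(\cdot)\chi_j'$. On such a block, use (18) and freeze the coefficients by (5). The two blocks then agree, because $\mathbb E\,\nu_m(\cdot/h)\,g(hD)\,\nu_n(\cdot/h)$ is the Fourier multiplier with symbol $(2\pi)^{-3}\hat\Gamma_{mn}*g$.

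## 7. The random Green function

**Proposition 11.** *Let $0<T_1<T_*$ and $B=\operatorname{Op}(b)$ with $b\in S$. There are $C$ and $s_0$ such that, on an overwhelming event, for all admissible $z$ with $s\ge s_0$,*
$$\big\|\mathcal S[BR]-\operatorname{Op}\Theta[bg_\omega]\big\|\le Ce^{-sT_1}+o(1).$$
*The term $o(1)$ is deterministic.*

*Proof.* Put $\mathcal D=\lambda V-hz\mathcal S[R]$. The resolvent identity gives
$$R-G=zG\mathcal DR+hG\big(z^2\mathcal S[R]-\Xi\big)R.\tag{23}$$

We first show that
$$\|\chi_j'BG\mathcal DR\chi_j'\|\prec h^{1/4}.\tag{24}$$
By Lemmas 6 and 7, $\|K\mathcal DK\|\prec1$. The operator $\mathcal D$ couples only adjacent cells, and $\|\mathcal D\|\prec\lambda$. So Lemma 5 gives, for local $L$,
$$\|K\mathcal DL\chi_j'\|+\|K\mathcal D^*L\chi_j'\|\prec\lambda .$$

Apply (9) first to $R\chi_j'$ and then to $G^*B^*\chi_j'$. Up to $O_\prec(\lambda)$, the operator in (24) becomes $\chi_j'\beta BG\mathcal DR\beta\chi_j'$. By (8), the square of its norm is at most
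$$C\operatorname{av}_{x,y}|\langle\mathcal DRk_y,G^*B^*k_x\rangle|^2 .$$
By (17), $G^*B^*k_x=K\phi$ with $\phi$ deterministic and $\|\phi\|\le C|\log h|^{1/2}$. Now (12) proves (24).

Let $\delta_B(z)=\max_j\|\chi_j'B(R-G)\chi_j'\|$, and let $\delta$ be this quantity for $B=1$. Lemmas 5 and 7 and (17) give $\delta\prec1$. All the quantities involved are Lipschitz in $z$ with constant $h^{-C}$. A union bound over a fine net therefore gives an overwhelming event on which, for all $z$ and $j$, the left side of (24) is at most $h^{1/5}$ for both $B$ and $1$, and $\delta\le h^{-1/100}$.

By (6), (7) and (22),
$$\|R\chi_j'\|^2\le\frac C{sh}(1+\delta),\qquad\|z^2\mathcal S[R]-\Xi\|\le C(\delta+e^{-sT_1})+o(1).$$
Insert these bounds and (17) into (23). On the event,
$$\delta_B\le\frac Cs(1+\delta)^{1/2}\big(\delta+e^{-sT_1}+o(1)\big)+Ch^{1/5}.\tag{25}$$

Take $B=1$. At $s=h^{-1/10}$, (25) gives $\delta=o(1)$. For $s\ge s_0$ with $s_0$ large, (25) shows that $\delta\le1$ implies
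$$\delta\le\tfrac13e^{-sT_1}+o(1)\le\tfrac12 .$$
By continuity in $s$, this bound holds on all of $[s_0,h^{-1/10}]$. Then (25) gives $\delta_B\le Ce^{-sT_1}+o(1)$, and (6) and (22) finish the proof. ∎

## 8. Proof of Theorem 1

Fix $T<T_1<T_*$. The operator $H=M^{-1}P$ is self-adjoint for the inner product $\langle M\cdot,\cdot\rangle$, and $u(t)=e^{-itH/h}u(0)$. Changing $u$ by $O(\lambda)$, we may assume $u(0)=M^{-1}f$. Then
$$R(z)f=\frac ih\int_0^\infty e^{izt/h}u(t)\,dt.\tag{26}$$

We have $(H\pm i)^{-1}=\operatorname{Op}((p\pm i)^{-1})+O(\lambda)$. By the Stone–Weierstrass theorem,
$$\phi(H)=\operatorname{Op}(\phi(p))+o(1)\qquad\text{for }\phi\in C_c^\infty(0,\infty),\tag{27}$$
in norm and uniformly in the realization.

Write $\langle b\rangle_t=\langle\operatorname{Op}(b)u(t),u(t)\rangle$. Write $X\approx Y$ if, for every $\varepsilon>0$, the event $\sup_{t\le T}|X-Y|\le\varepsilon$ is overwhelming, uniformly in $f$. Steps 1–4 prove
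$$\langle a\rangle_t-\langle a\rangle_0\approx\int_0^t\langle\mathcal La\rangle_r\,dr\qquad(a\in\mathcal A).\tag{28}$$

*Step 1: the energy identity.* Choose a real $\varphi\in C_c^\infty(0,\infty)$ equal to $1$ on the frequency set of $a$, and choose $I$ to contain a neighbourhood of its support. Put $\varphi_1(\omega)=\omega\varphi(\omega)$ and $B=\operatorname{Op}(a)$.

Differentiate $\langle B\varphi(H)u,\varphi(H)u\rangle$, using $H=P-\lambda VH$. With (27), this gives
$$\langle a\rangle_t-\langle a\rangle_0\approx\int_0^t\langle\varphi(p)t_a\varphi(p)\rangle_r\,dr-2\operatorname{Im}\mathcal J(t),\tag{29}$$
where
$$\mathcal J(t)=\frac1\lambda\int_0^t\langle V\varphi_1(H)u,B\varphi(H)u\rangle\,dr .$$

*Step 2: frequency representation.* Fix $s\ge s_0$, independent of $h$. For a family of operators $X(\omega)$ supported in $I$, define
$$v[X](t)=\frac{e^{st}}{2\pi i}\int e^{-i\omega t/h}X(\omega)R(\omega+ihs)f\,d\omega .$$
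By (26) and Plancherel's theorem,
$$\|v[X]\|_{L^2(0,T;L^2)}\le Ce^{sT}\sup_\omega\|X(\omega)\|,\tag{30}$$
with $C$ independent of $s$.

For scalar $\phi\in C_c^\infty(I)$, let $k(r)=\frac1{2\pi}\int e^{-i\omega r}\phi(\omega)\,d\omega$. Then
$$v[\phi](t)=\int_{-\infty}^{t/h}k(r)e^{shr}u(t-hr)\,dr,\qquad\phi(H)u(t)=\int_{\mathbb R}k(r)u(t-hr)\,dr .$$
Hence, on $[0,T]$,
$$\|v[\phi](t)-\phi(H)u(t)\|\le C_s\big(h+(1+t/h)^{-2}\big).\tag{31}$$

If $b_\omega\in S$ depends smoothly on $\omega$, then
$$v[\phi\operatorname{Op}(b_\omega)]=\operatorname{Op}\Big(\sum_\tau\phi(\Omega_\tau)\,b_{\Omega_\tau}\Pi_\tau\Big)u+o(1)\quad\text{in }L^2(0,T;L^2).\tag{32}$$
When $b_\omega$ does not depend on $\omega$, this follows from (27) and (31). In general, freeze $b_\omega$ on a fine partition of unity in $\omega$ and control the error by (30).

*Step 3: the collision term.* By (31),
$$\mathcal J(t)=\frac1\lambda\int_0^t\langle Vv[\varphi_1],Bv[\varphi]\rangle\,dr+O(\lambda).$$
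Insert the two frequency integrals and apply (11), divided by $h$, with $\psi_1=\psi_2=f$. Uniformly in $t\le T$,
$$\Big|\int_0^te^{2sr-i(\omega_1-\omega_2)r/h}\,dr\Big|\le\frac{C_sh}{h+|\omega_1-\omega_2|}.$$
By Minkowski's inequality, the supremum in $t$ of the resulting error is
$$\prec h^{1/4}\iint_{I\times I}\frac{\|K_{\omega_1,h}f\|\,\|K_{\omega_2,h}f\|}{h+|\omega_1-\omega_2|}\,d\omega_1d\omega_2\le Ch^{1/4}|\log h|^2 .$$
The last inequality uses Schur's test and $\int_I\|K_{\omega,h}f\|^2d\omega\le C|\log h|$. Therefore
$$\mathcal J(t)\approx\int_0^t\Big(\big\langle v[\varphi_1z\,\mathcal S[R]],Bv[\varphi]\big\rangle+\big\langle v[\varphi_1],v[\varphi z\,\mathcal S[BR]]\big\rangle\Big)dr .$$

Use Proposition 11 to replace $z\mathcal S[R]$ by $\omega\operatorname{Op}\Theta[g_\omega]$ and $z\mathcal S[BR]$ by $\omega\operatorname{Op}\Theta[ag_\omega]$. By (30) and (31), the cost on an overwhelming event is at most $Ce^{-s(T_1-T)}+o(1)$, with $C$ independent of $s$.

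Now apply (32). The resulting expression does not depend on $s$, and $s$ can be taken arbitrarily large. Hence $\mathcal J(t)\approx\int_0^t\langle b\rangle_r\,dr$, where
$$b=\sum_{\sigma,\tau}\varphi(\Omega_\sigma)\varphi(\Omega_\tau)\,\Pi_\sigma\Big(\Omega_\tau^2\,a\,\Theta[g_\omega]\big|_{\omega=\Omega_\tau}+\Omega_\sigma\Omega_\tau\,\Theta[ag_\omega]^*\big|_{\omega=\Omega_\sigma}\Big)\Pi_\tau .$$

*Step 4: identification.* By (29), the left side of (28) is $\approx\int_0^t\langle\varphi(p)t_a\varphi(p)+i(b-b^*)\rangle_r\,dr$.

Off-diagonal blocks do not contribute. Indeed, let $b'=\Pi_\sigma b'\Pi_\tau$ be smooth and compactly supported in $\xi\ne0$, with $\sigma\ne\tau$. Choose a real $\phi\in C_c^\infty(0,\infty)$ with $\phi(p)b'\phi(p)=b'$. By (27),
$$ih\frac d{dt}\langle\operatorname{Op}(b')\phi(H)u,\phi(H)u\rangle=\langle(\Omega_\tau-\Omega_\sigma)b'\rangle_t+o(1).$$
The time integral of the left side is $O(h)$, and every off-diagonal block has the form $(\Omega_\tau-\Omega_\sigma)b'$.

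For the diagonal blocks, use Lemma 4 and
$$i(g_\omega^*a-ag_\omega)=2\pi\sum_\sigma a_\sigma\,\delta(\Omega_\sigma-\omega).$$
The $\tau$ block is $\varphi(\Omega_\tau)^2(\mathcal La)_\tau=(\mathcal La)_\tau$. This proves (28).

*Step 5: integration.* Let $\Delta=T/n$ and $a_k=e^{k\Delta\mathcal L}a$ for $0\le k\le n$. Apply (28) to the finitely many symbols $a_k$ and $\mathcal La_k$. On an overwhelming event,
$$\langle a_k\rangle_{t+\Delta}=\langle a_k+\Delta\mathcal La_k\rangle_t+O(\Delta^2)=\langle a_{k+1}\rangle_t+O(\Delta^2),$$
with constants independent of $n$. For $t=k\Delta+r$ with $0\le r<\Delta$, telescoping gives
$$\langle a\rangle_t=\langle a_k\rangle_r+O(\Delta)=\langle e^{t\mathcal L}a\rangle_0+O(\Delta).$$
Taking $n$ large proves the theorem. ∎

## 9. Proofs of Proposition 2 and Corollary 3

*Proof of Proposition 2.* The direction of a ray turns at rate at most $\|\nabla c_\tau\|_\infty$. During a time shorter than $\pi/\|\nabla c_\tau\|_\infty$, it makes an acute angle with its direction at the midpoint. The ray therefore cannot return.

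The metrics are complete. If there are no conjugate points, $\exp_x$ is a covering of $\mathbb R^3$. It is then injective, so no ray returns.

Suppose now that $c_\tau$ is analytic. Near a solution of $\exp_x(r\theta)=x$ with $r>0$ and $\theta$ a unit vector, solve the component of this equation along the terminal velocity. The implicit function theorem places all nearby solutions on an analytic graph $r=r(\theta)$. Countably many such graphs cover all solutions.

If the returning directions had positive measure, then on one graph $\exp_x(r(\theta)\theta)=x$ would hold on a set of positive measure, and hence identically. By the first variation formula, $r$ would be constant. By analyticity, every geodesic from $x$ would return at time $r$. This is impossible for a minimizing geodesic from $x$ to a point at distance greater than $r$. ∎

*Proof of Corollary 3.* Here $p(\mathbf E,\mathbf H)=c\,(-\xi\times\mathbf H,\ \xi\times\mathbf E)$ and $V_1=\operatorname{diag}(I,0)$. There is one positive branch. With $\hat\xi=\xi/|\xi|$, its eigenspace has the orthonormal basis $b_\alpha=(z_\alpha,\hat\xi\times z_\alpha)/\sqrt2$. Write $W=\sum\mathcal W_{\alpha\gamma}b_\alpha b_\gamma^*$.

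Since $\Pi$ does not depend on $x$, we have $\Pi\{p,\Pi\}\Pi=0$. The matrix $ip_1$ has the form $(\mathbf E,\mathbf H)\mapsto(v\times\mathbf H,\ v\times\mathbf E)$ for a vector field $v(x)$. Its entries in the basis $b_\alpha$ are $\frac12(-v\cdot\hat\xi+v\cdot\hat\xi)\delta_{\alpha\gamma}=0$. Thus $N=0$.

Along a ray, $\dot\xi=-|\xi|\nabla c$, and $b_\alpha\cdot\dot b_\gamma=z_\alpha\cdot\dot z_\gamma=-nJ_{\alpha\gamma}$. So $\Pi\{\Omega,W\}\Pi$ has the matrix $\{\Omega,\mathcal W\}-n[J,\mathcal W]$.

Next, $b_\alpha(\xi)\cdot V_1b_\gamma(\xi')=\frac12\mathsf T_{\alpha\gamma}$. This gives the stated gain term, with
$$\sigma=2\pi c^2|\xi|^2\cdot\frac1{4c}\cdot\frac{\hat\Gamma(\xi-\xi')}{(2\pi)^3}.$$

Finally, because $\Gamma$ is radial, the $2\times2$ matrix of $\Sigma_\tau$ commutes with the orthogonal group of $\xi^\perp$. It is therefore a scalar $\varsigma$. From $g_\omega-g_\omega^*=2\pi i\,\Pi\,\delta(\Omega-\omega)$ we get $2\operatorname{Im}\varsigma\,I_2=\int\sigma\mathsf T\mathsf T^*dS$. The loss term is thus $-\Sigma\mathcal W$. ∎

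## References

- [BDH] A. Black, R. Drogin, F. Hernández, *Self-consistent equations and quantum diffusion for the Anderson model*, arXiv:2506.06468.
- [BSS] V. Bosboom, M. Schlottbom, F. L. Schwenninger, *On the unique solvability of radiative transfer equations with polarization*, arXiv:2203.03233.
- [Bu] M. Butz, *Kinetic limit for wave propagation in a continuous, weakly random medium*, dissertation, TU München, 2015.
- [C] T. Chen, *Convergence in higher mean of a random Schrödinger to a linear Boltzmann evolution*, arXiv:math-ph/0407037.
- [Ca] F. Castella, *The radiation condition at infinity for the high-frequency Helmholtz equation with source term: a wave packet approach*, arXiv:math/0503331.
- [Ch] S. Chandrasekhar, *Radiative Transfer*, Dover, 1960.
- [CK] F. Castella, A. Klak, *Radiation condition at infinity for the high-frequency Helmholtz equation: optimality of a non-refocusing criterion*, arXiv:1204.1477.
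- [EY] L. Erdős, H.-T. Yau, *Linear Boltzmann equation as the weak coupling limit of a random Schrödinger equation*, Comm. Pure Appl. Math. 53 (2000).
- [GMMP] P. Gérard, P. A. Markowich, N. J. Mauser, F. Poupaud, *Homogenization limits and Wigner transforms*, Comm. Pure Appl. Math. 50 (1997).
- [HKR] Y. He, A. Knowles, R. Rosenthal, *Isotropic self-consistent equations for mean-field random matrices*, Probab. Theory Related Fields 171 (2018).
- [LP] F. Lust-Piquard, *Inégalités de Khintchine dans $C_p$ $(1<p<\infty)$*, C. R. Acad. Sci. Paris 303 (1986).
- [LS] J. Lukkarinen, H. Spohn, *Kinetic limit for wave propagation in a random medium*, Arch. Ration. Mech. Anal. 183 (2007).
- [RPK] L. Ryzhik, G. Papanicolaou, J. B. Keller, *Transport equations for elastic and other waves in random media*, Wave Motion 24 (1996).
- [So] C. D. Sogge, *Concerning the $L^p$ norm of spectral clusters for second-order elliptic operators on compact manifolds*, J. Funct. Anal. 77 (1988).
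- [Sp] H. Spohn, *Derivation of the transport equation for electrons moving through random impurities*, J. Stat. Phys. 17 (1977).
- [SZ] C. D. Sogge, S. Zelditch, *Riemannian manifolds with maximal eigenfunction growth*, Duke Math. J. 114 (2002).
- [Zw] M. Zworski, *Semiclassical Analysis*, American Mathematical Society, 2012.
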